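\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\LL}{\mathcal{L}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[A limit set of positive measure]{A holomorphic foliation of the projective plane with a nowhere dense limit set of positive measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a foliation of degree two of $\PP^2$, without foliation cycle, whose limit set is nowhere dense and has positive Lebesgue measure. The Ahlfors dichotomy for Kleinian groups therefore fails for algebraic foliations. The example is a perturbation of a Lotka--Volterra system with three saddle-nodes. A convexity property of the $\ell^1$ norm provides a wandering open set. The three singular values of the Dulac maps are then placed so that the transverse dynamics imitates a random walk with positive drift.
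\end{abstract}

\maketitle

\section{Introduction}

\subsection{Limit sets and the Ahlfors dichotomy}
Let $\FF$ be a singular holomorphic foliation of a compact complex surface. Following Deroin, Dupont and Kleptsyn \cite{DDK}, we call \emph{limit set} of $\FF$ a closed saturated set, containing some leaf, which lies in the closure of every leaf. There is at most one such set. By a theorem of Dinh, Nguy\^en and Sibony \cite{DNS}, it exists when the surface is K\"ahler and

\medskip
\textit{(*) all singular points are hyperbolic, and there is no foliation cycle.}
\medskip

\noindent Here a foliation cycle is a nonzero closed positive current directed by $\FF$.

The dynamics of a Riccati foliation is that of a finitely generated group of M\"obius transformations. For finitely generated Kleinian groups, the limit set is the whole sphere or has measure zero. This is Ahlfors' conjecture, now a theorem \cite{Ahlfors,Canary,Agol,CG}. For polynomial maps the corresponding statement is false, by the work of Buff--Ch\'eritat \cite{BC} and Avila--Lyubich \cite{AL}. Their examples rely on a recurrent critical point, whereas holonomy maps are local biholomorphisms.

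It is natural to ask on which side algebraic foliations fall. Proper limit sets beyond the Riccati case were found only recently, by Alvarez--Deroin \cite{AD} near the Jouanolou foliation of degree two, and by Gehlawat \cite{G1,G2} in every degree. These foliations are structurally stable, and their limit sets are expected to have measure zero. The main theorem of \cite{DDK} says that, under (*), the complement of a limit set of measure zero, or more generally of a thin one, is a modification of a Stein domain. Its authors point out that no foliation is known whose limit set is proper and has positive measure \cite[Section 1.3]{DDK}. We construct one.

\subsection{Main result}
With indices taken modulo $3$, let $\FF_a$, $a\in\C^3$, be the foliation of $\PP^2$ defined by the homogeneous vector field
\begin{equation}\label{eq:V}
V_a:\qquad \dot z_j=z_jz_{j+1}+a_j\,z_{j+1}z_{j+2}+a_ja_{j+1}\,z_{j+2}z_j .
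\end{equation}
For small $a$ it has degree two and four singular points. One is hyperbolic and three are saddle-nodes.

\begin{theorem}\label{t:main}
There are arbitrarily small $a\in\C^3$ such that $\FF_a$ has a limit set which is nowhere dense and has positive Lebesgue measure. These foliations have no foliation cycle, and in particular no invariant algebraic curve.
\end{theorem}

The proof has three steps, and uses no renormalization theory.

The \emph{first step} shows that, for every small $a$, some flow box meets each leaf in at most one plaque (Proposition \ref{p:wandering}). We use the idea of \cite{AD} of finding a norm whose critical points along the solutions are all minima. For $a=0$ the $\ell^1$ norm works. The computation is the limiting case $d\to\infty$ of Gehlawat's estimate for the Jouanolou field \cite[Section 4]{G1}. The new difficulty comes from the saddle-nodes, where the gradient degenerates.

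The \emph{second step} selects the parameter. The Dulac map of a saddle-node has the form $w\mapsto v+e^{-w}$, and its omitted value $v$ plays the role of a critical value. The three values are independent coordinates on the parameter space. We make them shadow a sequence of hyperbolic fixed points $w_n$ of the holonomy, the value number $n+1$ (modulo $3$) staying for a long time near $w_n$. The infinitely many conditions are solved at once, as a fixed point of a pull-back map, in the spirit of the spider algorithm \cite{HS}.

In the \emph{third step} we follow the points which leave a neighborhood of $w_n$. About half of them are carried close to $w_{n+2}$, about half close to $w_{n-1}$, and we give up a proportion $O(n^{-3})$. This walk has positive drift, so a set of positive area survives forever. Three saddle-nodes are used precisely here: with two, the same scheme would give steps $\pm1$. Random walk arguments of this kind go back to Bruin, Keller, Nowicki and van Strien \cite{BKNS}, see also \cite{AL}, and our nested sets are in the style of McMullen \cite{McM}.

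\subsection{Other surfaces, and hyperbolic singularities}
Taking pull-backs, we obtain the following.

\begin{corollary}\label{c:surfaces}
Every smooth projective surface carries a holomorphic foliation such that no leaf is dense and the closure of every leaf has positive Lebesgue measure.
\end{corollary}

Our examples satisfy the second half of (*) but not the first, and the method depends on the saddle-nodes. We do not address the question of \cite{DDK} on thinness, and we leave the following open.

\begin{question}
Does the Ahlfors dichotomy hold for the foliations satisfying (*)?
\end{question}

\subsection{Organization of the article}
Section \ref{s:prelim} describes the saddle-nodes and their Dulac maps. The first step is carried out in Section \ref{s:wandering}. In Section \ref{s:limit} we single out a polydisc of parameters for which the limit set exists. Sections \ref{s:parameter} and \ref{s:measure} contain the second and third steps.

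\section{Preliminaries}\label{s:prelim}

\subsection{Conventions}
Leaves are taken in the regular part of the foliation. A \emph{holonomy map} is a holomorphic map between open subsets of transversals which is locally given by transport along the leaves. Such maps are stable under composition and local inversion. We write $D(c,R)$ for the open disc of center $c$ and radius $R$. The letter $K$ denotes positive constants which may change from line to line, and $f\asymp g$ means $K^{-1}g\le f\le Kg$.

We use Koebe's distortion theorem in the following form. If $f$ is univalent on $D(0,R)$ and $y,y'\in D(0,R/2)$, then
\begin{equation}\label{eq:koebe}
\log\frac{f(y)-f(y')}{f'(0)(y-y')}=O\Big(\frac{|y|+|y'|}{R}\Big),
\end{equation}
with an absolute constant, for the branch which vanishes at the origin. For $y=y'$ this bounds $\log (f'(y)/f'(0))$.

\subsection{Singular points}
The foliation $\FF_0$ preserves the three lines $z_j=0$. Its singular points are the vertices $p_1=[1:0:0]$, $p_2=[0:1:0]$, $p_3=[0:0:1]$, and the point $[1:1:1]$, where the eigenvalues are $e^{\pm2\pi i/3}$. The family \eqref{eq:V} is invariant under the simultaneous cyclic permutation of the $z_j$ and the $a_j$, so it suffices to describe $p_1$.

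In the chart $(x^\circ,y^\circ)=(z_2/z_1,z_3/z_1)$, the field $V_a/z_1$ induces a vector field with linear part
\[
\dot x^\circ=a_2(y^\circ+a_3x^\circ),\qquad \dot y^\circ=y^\circ+a_3x^\circ .
\]
For $a=0$ this field is $\dot x^\circ=x^\circ(y^\circ-x^\circ)$, $\dot y^\circ=y^\circ(1-x^\circ)$. Hence, for small $a$, the $p_j$ are saddle-nodes of multiplicity two, and the only other singular point is hyperbolic and close to $[1:1:1]$. From now on $a$ is small, and all estimates are uniform in $a$.

The next lemma is a weak form of Dulac's normal form, see \cite{IY,MR}. We write $r=|x|+|y|$.

\begin{lemma}\label{l:normal}
There are coordinates $(x,y)$ centered at $p_1$, holomorphic in $a$, in which $\FF_a$ is defined by
\[
Y=-x^2\partial_x+\big(y+x\,C(x,y)\big)\partial_y,\qquad |C(x,y)|\le K(|y|+|a||x|).
\]
For $a=0$ they are tangent to $(x^\circ,y^\circ)$ and have the same axes. The lift $\widetilde Y$ of $Y$ to $\C^3$ which is proportional to $V_a$ satisfies
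\begin{equation}\label{eq:logz}
\widetilde Y\log z_1=x+O\big((|x|+|a|)\,r\big).
\end{equation}
\end{lemma}

\begin{proof}
Diagonalize the linear part, divide by the nonzero eigenvalue, and straighten the strong separatrix, which depends holomorphically on $a$. The field becomes $xA\,\partial_x+B\,\partial_y$, with $A(0,0)=0$ and $B=y+O(r^2)$. Replace $x$ by $x\exp\big(-\int_0^yA(0,s)B(0,s)^{-1}ds\big)$. Then $A(0,y)=0$, so $xA=-x^2E$, and $E(0,0)=1$ when $a=0$. Rescale $x$ so that $E(0,0)=1$ for all $a$, divide the field by $E$, and linearize it on $\{x=0\}$ by a change of $y$.

This gives the form of $Y$, with $C(0,0)=0$. For $a=0$ each step preserves the axes, so $C(x,0)=0$. The bound on $C$ follows. Finally, $\widetilde Y\log z_1$ is holomorphic in $(x,y,a)$, vanishes at $x=y=0$, and equals $x(1+O(r))$ for $a=0$.
\end{proof}

We use the corresponding coordinates at $p_2$ and $p_3$, and call their small domains the \emph{normal charts}. With $\xi=1/x$, the leaves other than $\{x=0\}$ are the graphs of the solutions of
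\begin{equation}\label{eq:ode}
\frac{dy}{d\xi}=y+\frac1\xi\,C\Big(\frac1\xi,y\Big).
\end{equation}
Let $L_j$ be the leaf containing the strong separatrix $\{x=0,\ y\ne0\}$ of $p_j$. Fix a small $y_0>0$, and let $T_j$ be a small disc around $x=0$ in the transversal $\{y=y_0\}$, with coordinate $x$.

\subsection{Holonomy and Dulac maps}
The holonomy $h_j$ of $L_j$ along the circle $|y|=y_0$ reads
\begin{equation}\label{eq:h}
\xi\longmapsto\xi+2\pi i+O(1/\xi),
\end{equation}
with derivative $1+O(\xi^{-2})$. We take $T_j$ so small that each of its points tends to $0$ under iteration of $h_j$ or of $h_j^{-1}$.

\begin{lemma}\label{l:dulac}
There are a sector $\Sigma=\{|\arg w|<\pi/4,\ \Re w>R\}$, univalent maps $X_j:\Sigma\to T_j$ and points $v_j\in T_{j+1}$, all holomorphic in $a$, such that:
\begin{enumerate}
\item $X_j(w)\sim 1/w$ and $X_j'(w)\sim-1/w^2$ as $w\to\infty$;
\item $X_j(w)\mapsto v_j+e^{-w}$ is a holonomy map from $X_j(\Sigma)$ to $T_{j+1}$;
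\item $a\mapsto v=(v_1,v_2,v_3)$ is a local biholomorphism at $0$, with $v(0)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $j=1$ and fix a large real number $\xi_0$. The operator
\[
y\longmapsto-\int_0^\infty \frac{e^{-s}}{\xi+s}\,C\Big(\frac1{\xi+s},y(\xi+s)\Big)\,ds
\]
is a contraction on the holomorphic functions on $\{\Re\xi>\xi_0/2\}$ bounded by $1/|\xi|$. Its fixed point $\hat y$ is the only solution of \eqref{eq:ode} with this bound. It is holomorphic in $a$ and vanishes for $a=0$. For any other solution with $|y|\le2y_0$, the difference $\tilde y=y-\hat y$ satisfies $d\log\tilde y/d\xi=1+O(1/\xi)$.

Start from the point of $T_1$ with coordinate $1/\xi$, where $|\arg\xi|<\pi/3$ and $|\xi|$ is large, and follow the segment from $\xi$ to $\xi_0$. Along it $|\tilde y|$ decreases, so the solution stays in the chart, and
\[
\log\tilde y(\xi_0)=-\xi+O(\log|\xi|).
\]
For $a=0$, the axis $\{y=0\}$ lies in the line $z_3=0$, which is the closure of $L_2$. A path in this line thus defines, for all small $a$, a univalent holonomy map from a fixed neighborhood of $y=0$ in $\{\xi=\xi_0\}$ to $T_2$. Let $v_1$ be the image of $\hat y(\xi_0)$. The image of our starting point is then $v_1+e^{-w}$, where $w=\xi+O(\log|\xi|)$. By Cauchy's estimates, $dw/d\xi\to1$ in any smaller sector. So $\xi\mapsto w$ is univalent on a truncated smaller sector, and by Rouch\'e's theorem its image contains $\Sigma$ for $R$ large. Inverting this map gives (1) and (2).

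When $a_3=0$, the line $z_3=0$ is invariant. It is the strong separatrix at $p_2$, and it is tangent to the kernel of the linear part at $p_1$, where it therefore contains the graph of $\hat y$. Hence $v_1=0$ on $\{a_3=0\}$. For $a=(0,0,a_3)$, the foliation is given in the chart $(p,q)=(z_1/z_2,z_3/z_2)$ by
\[
\dot p=p(1-q),\qquad \dot q=pq+a_3p-q^2 .
\]
The derivative at $a_3=0$ of a family of solutions $q(p)$ deforming $q=0$ satisfies $q'=q+1$. For the strong separatrix of $p_2$ it vanishes at $p=0$, so it is $e^p-1$. On the graph of $\hat y$, the function $q=y^\circ/x^\circ$ is uniformly bounded as $p\to+\infty$. So is its derivative in $a_3$, which must then be $-1$. The two derivatives differ everywhere, hence $\partial v_1/\partial a_3\neq0$ at $a=0$. By symmetry we get (3).
\end{proof}

\section{A wandering open set}\label{s:wandering}

The goal of this section is the following statement.

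\begin{proposition}\label{p:wandering}
For every small $a$, there is a flow box $\Omega$ of $\FF_a$ which meets each leaf in at most one plaque.
\end{proposition}

We work on the complex orbits of $V_a$ in the complement of the three coordinate axes of $\C^3$. Let $t$ be the complex time. For a real function $f$ we write $f'=2\,\partial f/\partial t$.

\subsection{A norm without saddles}

\begin{lemma}\label{l:triangle}
On the orbits of $V_0$ in $(\C^*)^3$, every critical point of $\Phi=|z_1|+|z_2|+|z_3|$ is a nondegenerate local minimum.
\end{lemma}

\begin{proof}
Put $u_j=|z_j|z_{j+1}$ and $\Pi=|z_1z_2z_3|$, so that $\Phi'=u_1+u_2+u_3$ and $1/|z_j|=|u_{j+1}|/\Pi$. We compute
\begin{align*}
4\Pi\,\Phi_{t\bar t}&=\Pi\sum|z_j||z_{j+1}|^2=\sum|u_{j+1}||u_j|^2,\\
4\Pi\,\Phi_{tt}&=\Pi\sum|z_j|(z_{j+1}^2+2z_{j+1}z_{j+2})=\sum|u_{j+2}|(u_{j+1}^2+2u_ju_{j+1}).
\end{align*}
At a critical point $u_{j+1}^2+2u_ju_{j+1}=u_{j+2}^2-u_j^2$, hence
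\[
4\Pi\,\Phi_{tt}=\sum\big(|u_j|-|u_{j+2}|\big)u_j^2 .
\]
The triangle inequality gives $\big||u_j|-|u_{j+2}|\big|\le|u_{j+1}|$. This is strict when $|u_{j+1}|$ is the largest of the three moduli, because none of them vanishes. Thus $|\Phi_{tt}|<\Phi_{t\bar t}$.
\end{proof}

We now remove the singularities of $\Phi$ along the coordinate planes. Let $\chi:[0,\infty]\to[0,1]$ be smooth, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty]$. For a small $\kappa>0$, set
\[
N=\sum_j|z_j|\,\chi(\tau_j/\kappa),\qquad \tau_j=\frac{|z_j|}{|z_{j+1}|}+\frac{|z_j|}{|z_{j+2}|}.
\]
The function $N$ is Lipschitz, smooth outside the axes, and satisfies $N(\lambda z)=|\lambda|N(z)$ and $\max|z_j|\le N\le\Phi$.

Suppose that $a=0$ and $\tau_3\le2\kappa$. Then $|z_3|\le2\kappa\min(|z_1|,|z_2|)$, and the first two cut-off factors equal $1$ nearby. Since $(\log|z_j|)'=z_{j+1}$, we get
\[
N'=|z_1|z_2+O\big(|z_3|\max|z_j|\big)=|z_1|z_2+O(\kappa|z_1z_2|),
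\]
with constants independent of $\kappa$. We fix $\kappa$ so small that, for $a=0$ and every $j$,
\begin{equation}\label{eq:cutoff}
\tau_j\le2\kappa\quad\Longrightarrow\quad|N'|\ge\tfrac12|z_{j+1}z_{j+2}| .
\end{equation}
By Lemma \ref{l:triangle}, all the critical points of $N$ on the orbits of $V_0$ are then nondegenerate minima. One of them lies above the regular point $p_*=[e^{4\pi i/3}:1:e^{2\pi i/3}]$, which we may assume to be far from the normal charts.

For small $a$, let $W$ be the real vector field $\dot z=-\overline{N'}\,V_a/N^3$. It is tangent to the orbits and commutes with the action of $\C^*$. Its flow is complete, because $V_a$ vanishes on the axes. Along its trajectories,
\begin{equation}\label{eq:descent}
\frac{d}{ds}\log N=-\Delta^2,\qquad\text{where }\Delta=|N'|/N^2 .
\end{equation}
The function $\Delta$ is continuous on $\PP^2$ and vanishes at the $p_j$.

\subsection{The gradient flow near the saddle-nodes}
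Given $r_0,\alpha>0$, we define in the normal chart at $p_j$
\[
\mathcal U_j=\{r<r_0\},\qquad \mathcal R_j=\mathcal U_j\cap\big\{\,\big|x+|y|\big|<\alpha|x|\,\big\}.
\]

\begin{lemma}\label{l:well}
One can choose $\alpha$ and $r_0$ such that, for all small $a$:
\begin{enumerate}
\item $\Delta\ge r/K$ on $\mathcal U_j\setminus\mathcal R_j$;
\item a trajectory of $W$ starting above $\mathcal R_j$ stays above the normal chart at $p_j$ for all positive times.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $j=1$. We first prove (2). Normalize the starting point by $z_1=1$, let $\xi_1$ be its coordinate $1/x$, and put $M=|\xi_1|>1/r_0$. At this point
\[
|y|\asymp 1/M,\qquad \Re\xi_1\le-M\sqrt{1-\alpha^2},\qquad N\le1+K/M .
\]
For a small $\beta>0$, consider the rectangle
\[
\mathcal Q=\big\{|\Im(\xi-\xi_1)|\le2M,\ \ -M\le\Re(\xi-\xi_1)\le\log(\beta M)\big\}.
\]
For $\alpha$ and $r_0$ small, $|\xi|\ge M/2$ on $\mathcal Q$. We continue the solution of \eqref{eq:ode} over $\mathcal Q$, first vertically and then horizontally. The constants below do not depend on $\alpha$ or $\beta$.

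On the vertical segment through $\xi_1$, the function $g=|y|+|a|/M$ has derivative at most $Kg/M$ in absolute value. So $g\asymp1/M$ there, and $|y|\asymp1/M$ if $a$ is small. To the left of this segment, \eqref{eq:ode} gives $|y|\le K/M$. To the right, $d\log y/d\xi=1+O(1/M)$, so $|y|\asymp e^{\Re(\xi-\xi_1)}/M$. Hence the solution stays in the normal chart if $\beta$ is small, and $|y|\asymp\beta$ on the right side of $\mathcal Q$. Moreover $\int r\,|d\xi|\le K$ along our paths. By \eqref{eq:logz}, on the lift of $\mathcal Q$ to the orbit we have
\[
\log z_1=\log(\xi/\xi_1)+O(1/M+|a|).
\]

Fix $\beta$. Below, $o(1)$ tends to $0$ with $r_0$ and $a$. On the left, upper and lower sides of $\mathcal Q$ we have $|\xi|\ge3M/2$, so $N\ge|z_1|\ge3/2-o(1)$. On the right side, $|y^\circ|\ge\beta/K$ and $x^\circ=o(1)$. Thus $\tau_1,\tau_3\ge1$ there, and
\[
N\ge|z_1|(1+|y^\circ|)\ge\sqrt{1-\alpha^2}\,(1+\beta/K)-o(1).
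\]
Fix $\alpha$ such that $\sqrt{1-\alpha^2}\,(1+\beta/K)>1$. If $r_0$ and $a$ are small, $N$ is larger on the boundary of the lifted rectangle than at the starting point. Since $N$ decreases along $W$, this proves (2).

For (1), normalize again by $z_1=1$ and suppose first that $a=0$. If all $\tau_j$ exceed $2\kappa$, then $N'=x+|y|+O(r^2)$, and $|x+|y||\ge\alpha r/3$ outside $\mathcal R_1$. Otherwise $\tau_2\le2\kappa$ or $\tau_3\le2\kappa$, and \eqref{eq:cutoff} gives $|N'|\ge r/4$. Passing from $0$ to $a$ changes $N'$ by $O(|a|r)$, because $N$ is Lipschitz and $V_a$ vanishes on the axis. So (1) holds for $r_0$ and $a$ small.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:wandering}]
Fix $\alpha$ and $r_0$ as above. By compactness, for small $a$, the zeros of $\Delta$ outside the $\mathcal U_j$ correspond to nondegenerate minima of $N$ on the orbits. By the implicit function theorem, there is a flow box $\Omega$ near $p_*$ in which every plaque contains such a zero.

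Suppose that a leaf different from $L_1,L_2,L_3$ meets $\Omega$ in two plaques. An orbit $\mathcal O$ above this leaf contains two distinct local minima $m,m'$ lying above $\Omega$. The basin $\mathcal B\subset\mathcal O$ of $m$ for $W$ is open and does not contain $m'$. Since $\mathcal O$ is connected, $\mathcal B$ has a boundary point. Its trajectory $z(s)$ stays in $\partial\mathcal B$, so $N(z(s))\ge N(m)$. By \eqref{eq:descent},
\[
\int_0^\infty\Delta(z(s))^2\,ds<\infty ,
\]
and by uniform continuity $\Delta(z(s))\to0$.

The projection of $z(s)$ to $\PP^2$ never enters an $\mathcal R_j$. Otherwise some trajectories in $\mathcal B$ would do the same, and by Lemma \ref{l:well}(2) they could not converge to $m$. Nor does it accumulate on a zero of $\Delta$ outside the $\mathcal U_j$. Otherwise $z(s)$ would belong to the open basin of a minimum in $\mathcal O$, and such a basin does not meet $\partial\mathcal B$. By Lemma \ref{l:well}(1), the projection therefore converges to one of the $p_j$, and $r\le K\Delta$ along it for large $s$.

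The leaf is not $L_j$, so $x\neq0$. As $|d\xi/ds|\le K\Delta$, we obtain
\[
\Big|\frac{d\log x}{ds}\Big|=|x|\,\Big|\frac{d\xi}{ds}\Big|\le K\Delta^2 ,
\]
which is integrable. Hence $x$ does not tend to $0$, a contradiction.

Finally, if some $L_j$ met $\Omega$ in two plaques, the holonomy between these plaques would show that uncountably many leaves do the same.
\end{proof}

\section{Existence of the limit set}\label{s:limit}

\begin{lemma}\label{l:accumulate}
For small $a$, the closure of every leaf contains one of the $L_j$.
\end{lemma}

\begin{proof}
We recall from \cite{CLS} that the closure $Z$ of a leaf meets every line. Indeed, suppose that $Z$ is compact in an affine chart with coordinates $(p,q)$. Choose polynomials $g_i$ whose common zeros are the singular points in this chart. The function $(1+|p|^2+|q|^2)\sum|g_i|^2$ attains its maximum on $Z$ at a regular point. It is strictly subharmonic along the leaf through this point, which is absurd.

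Let first $a=0$. We claim that $Z$ contains some $L_j$. This is clear if $Z$ contains a regular point of a coordinate line. If not, $Z$ contains points off the axes tending to a vertex $p_j$. Near $p_j$, \eqref{eq:ode} reads $d\log y/d\xi=1+O(1/\xi)$. Starting from such a point, move $\xi$ along a circle $|\xi|=\mathrm{const}$ to the positive real axis, and then towards $+\infty$. At some time $|y|$ reaches $y_0$, and $|x|$ has not increased. Passing to the limit, we find a point of $L_j$ in $Z$. This proves the claim, and shows that every leaf of $\FF_0$ meets some $T_j$.

Now fix a line $\Gamma$ containing no singular point of $\FF_0$. By compactness of $\Gamma$, for small $a$, every leaf of $\FF_a$ through a point of $\Gamma$ meets some $T_j$. By \eqref{eq:h} it accumulates on $L_j$. Since the closure of any leaf meets $\Gamma$, the lemma follows.
\end{proof}

From now on we use $v=(v_1,v_2,v_3)$ as the parameter. For a large integer $k$, put
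\[
c=\frac1{2\pi ik},\qquad \mathcal A=\{v:\ |v_j-c|\le|c|/10\ \text{ for all }j\},\qquad U=\{|t|\le|c|/2\}.
\]
We regard $U$ as a subset of each $T_j$. If $v\in\mathcal A$ and $t\in U$, then $-\log(t-v_j)=\log k+O(1)$ belongs to $\Sigma$. So, for $m\ge k$,
\[
\gamma_{j,m}(t)=h_j^m\circ X_j\big(-\log(t-v_j)\big)
\]
defines a univalent holonomy map from a neighborhood of $U\subset T_{j+1}$ to $T_j$. By \eqref{eq:h}, $1/\gamma_{j,m}=2\pi im+O(\log m)$, uniformly in $k$. We fix $k$ so large that, with the notation $\gamma_j=\gamma_{j,10k}$,
\begin{equation}\label{eq:gamma}
\gamma_{j,k}(U)\subset D(c,|c|/10),\qquad \gamma_j(U)\subset D(c/10,|c|/100),
\end{equation}
and that Proposition \ref{p:wandering} and Lemma \ref{l:accumulate} apply on $\mathcal A$. All constants may now depend on $k$. In the coordinate $\xi$, the derivative of $h_j^m$ along our orbits is a product of factors $1+O(\xi^{-2})$, and its logarithm is bounded. Therefore, uniformly on $\mathcal A\times U$,
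\begin{equation}\label{eq:gammam}
\gamma_{j,m}\to0\quad\text{and}\quad\log\gamma_{j,m}'=-2\log m+O(1)\quad\text{as }m\to\infty .
\end{equation}
Here and below, an estimate on a logarithm refers to a branch which is continuous in all variables and parameters.

\begin{proposition}\label{p:limit}
For $v\in\mathcal A$, the leaves $L_1,L_2,L_3$ have the same closure $\LL$. It is the limit set of the foliation, and it is nowhere dense.
\end{proposition}

\begin{proof}
The points $\gamma_{j,m}(0)\in T_j$ belong to $L_{j+1}$ and tend to $0$. So $L_{j+1}$ accumulates on $L_j$, and the three closures coincide. By Lemma \ref{l:accumulate}, $\LL$ is the limit set. Two leaves through different plaques of $\Omega$ have disjoint closures in $\Omega$, hence $\LL\cap\Omega=\emptyset$. The boundary of $\LL$ in the connected set of regular points is thus nonempty, closed and saturated. It contains a leaf, and so it contains all the regular points of $\LL$.
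\end{proof}

\section{Choice of the parameter}\label{s:parameter}

We shrink $\Sigma$ so that $X_j(\Sigma)\subset D(0,|c|/100)$. The objects $T_n$, $X_n$, $v_n$, $\gamma_n$ are now indexed by all integers, with period $3$. Set
\[
R_n=e^{n^4},\qquad\rho_n=\sqrt{R_n},\qquad q_n=2\pi\Big\lfloor\frac{\rho_n}{2\pi}\Big\rfloor,\qquad m_n=\Big\lfloor\frac{R_{n+1}}{\log\rho_n}\Big\rfloor .
\]
We only consider $n\ge n_0$, where $n_0$ is large. The constants do not depend on $n$ or $n_0$.

We are going to define inverse branches of the Dulac maps in which $v_n$ is replaced by a provisional value $b_n$. These depend continuously on a point $(v,s)$ of the compact convex set
\[
\mathcal P=\mathcal A\times\prod_{n\ge n_0}\{|s_n|\le K_0\},
\]
where $K_0$ is the constant in \eqref{eq:ell} below. We then choose $(v,s)$ so that $b_n=v_n$ for all $n$.

\subsection{Construction of the branches}
We define by induction univalent maps $\psi_n:U\to T_{n+1}$ and numbers $\lambda_n$, continuous on $\mathcal P$, such that
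\begin{equation}\label{eq:lambda}
\psi_n'(0)=e^{-\lambda_n},\qquad|\lambda_n-R_n|\le R_n/n .
\end{equation}
For $n=n_0,n_0+1,n_0+2$, take $\psi_n=\gamma_{n+1,k}\circ\gamma_{n+2,m}$ with $m=\lfloor e^{R_n/2}\rfloor$. Then \eqref{eq:lambda} follows from \eqref{eq:gammam}.

Suppose that $\psi_n$ is defined. Put
\[
\Psi_n=\psi_n\circ X_n:\Sigma\to T_{n+1},\qquad\omega_n=\lambda_n+s_n,\qquad b_n=\Psi_n(\omega_n).
\]
Note that $D(\omega_n,R_n/4)\subset\Sigma$. We attach two univalent maps to these data.

The first one is
\[
\ell_n(t)=-\log\big(\psi_n(\gamma_n(t))-b_n\big),\qquad t\in U .
\]
Apply \eqref{eq:koebe} to $\psi_n$ at the points $\gamma_n(t)\in D(c/10,|c|/100)$ and $X_n(\omega_n)\in D(0,|c|/100)$. For the resulting branch of the logarithm,
\begin{equation}\label{eq:ell}
|\ell_n-\lambda_n|\le K_0,\qquad\log\ell_n'=O(1),
\end{equation}
where $K_0$ depends only on $k$. In particular $\ell_n(U)\subset\Sigma$.

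The second one is
\[
G_n(w)=-\log\big(\Psi_n(w)-b_n\big),\qquad w\in D_n:=D(\omega_n+i\rho_n,\rho_n/2).
\]
By \eqref{eq:koebe} applied to $\Psi_n$ on $D(\omega_n,R_n/4)$, we have on $D_n$
\[
\Psi_n(w)-b_n=\Psi_n'(\omega_n)(w-\omega_n)(1+o(1)),\qquad\Psi_n'(w)=\Psi_n'(\omega_n)(1+o(1)).
\]
Moreover $\log\Psi_n'(\omega_n)=-\lambda_n+O(n^4)$, by Lemma \ref{l:dulac}(1). Since $q_n\in2\pi\Z$, we can choose the branch so that
\begin{equation}\label{eq:G}
G_n=\lambda_n+iq_n+O(n^4),\qquad\log G_n'=-\log\rho_n+O(1).
\end{equation}
Hence $G_n$ maps $D_n$ into $D(\omega_n+i\rho_n,Kn^4)\Subset D_n$. The map $\ell_n+iq_n$ sends $U$ into the same small disc.

For $n\ge n_0+2$, we complete the induction by setting
\begin{align}
\Theta_n&=\Psi_{n-2}\circ\ell_{n-2}\circ\gamma_{n-1}\circ X_n:\ \Sigma\to T_{n-1}=T_{n+2},\label{eq:Theta}\\
\psi_{n+1}&=\Theta_n\circ G_n^{m_n}\circ(\ell_n+iq_n).\label{eq:psi}
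\end{align}
These maps are univalent. By the chain rule,
\begin{equation}\label{eq:Thetaprime}
\log\Theta_n'=-\lambda_{n-2}+O(n^4)\quad\text{on }D_n .
\end{equation}
Thus $\psi_{n+1}'(0)=e^{-\lambda_{n+1}}$, with
\[
\lambda_{n+1}=\lambda_{n-2}+m_n\log\rho_n+O(m_n+n^4)=R_{n+1}\big(1+O(n^{-4})\big).
\]
This gives \eqref{eq:lambda} at rank $n+1$.

Formula \eqref{eq:Thetaprime} is the key to the construction. The disc $D_n$ lies at depth about $R_n$ in $\Sigma$, yet the derivative of $\Theta_n$ on it is comparable to that of $\psi_{n-2}$, up to a power of $R_n$.

\subsection{The fixed point}

\begin{proposition}\label{p:parameter}
There is $(v,s)\in\mathcal P$ such that $b_n=v_n$ for all $n\ge n_0$. For this parameter, once $\Sigma$ is identified with $X_n(\Sigma)\subset T_n$, the maps $\psi_n$, $\ell_n$, $\ell_n+iq_n$, $G_n$ and $\Theta_n$ are holonomy maps.
\end{proposition}

\begin{proof}
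For $n\ge n_0$, consider the point of $U$ given by
\[
t_n=\gamma_{n+1}\circ X_{n+2}\circ G_{n+2}^{m_{n+2}}\circ(\ell_{n+2}+iq_{n+2})\circ X_{n+3}(\omega_{n+3}).
\]
By \eqref{eq:Theta} and \eqref{eq:psi}, we have $b_{n+3}=\Psi_n(\ell_n(t_n))$. Define a map on $\mathcal P$ by
\[
v_n\mapsto b_n\quad(n_0\le n\le n_0+2),\qquad s_n\mapsto\ell_n(t_n)-\lambda_n\quad(n\ge n_0).
\]
It takes its values in $\mathcal P$, by \eqref{eq:gamma} and \eqref{eq:ell}. Each component is a continuous function of finitely many coordinates. The Schauder--Tychonoff theorem provides a fixed point. At this point $\ell_n(t_n)=\omega_n$, so $b_{n+3}=b_n$ for all $n$, and hence $b_n=v_n$.

The first three $\psi_n$ are holonomy maps. If $\psi_n$ is one, then so are $\ell_n$, $\ell_n+iq_n$ and $G_n$. Indeed, each of them is the composition of a holonomy map with an inverse branch of $w\mapsto v_n+e^{-w}$, and Lemma \ref{l:dulac}(2) applies. We conclude by induction, using \eqref{eq:Theta} and \eqref{eq:psi}.
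\end{proof}

\section{Measure of the limit set: proof of Theorem \ref{t:main}}\label{s:measure}

We fix the parameter given by Proposition \ref{p:parameter}. Throughout this section $n$ is large.

\subsection{Passing near the fixed points}
By \eqref{eq:G}, $G_n$ has an attracting fixed point $w_n=\lambda_n+iq_n+O(n^4)$, and $\mu_n=1/G_n'(w_n)$ satisfies $|\mu_n|\asymp\rho_n$. The Koenigs coordinate $\varphi_n=\lim\mu_n^m(G_n^m-w_n)$ is univalent on $D_n$. By Koebe's one-quarter theorem, its inverse $P_n$ is defined on $D(0,\rho_n/10)$. It satisfies
\begin{equation}\label{eq:P}
P_n(\zeta/\mu_n)=G_n(P_n(\zeta)),\qquad P_n(\zeta)=w_n+\zeta+O(|\zeta|^2/\rho_n),
\end{equation}
the estimate being valid for $|\zeta|\le\rho_n/20$. Consider the zone
\[
Z_n=\{w\in\Sigma:\ \Re\lambda_{n-2}+e^n<\Re w<\Re\lambda_{n+1}-e^n\},
\]
which we view in $T_{n+1}$ by means of $X_{n+1}$. Its points follow the singular value $v_{n+1}$ to the neighborhood of $w_n$, in the following sense.

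\begin{lemma}\label{l:release}
There are $\theta_n\in\C$ and a holomorphic function $\eta_n(w)=\theta_n-w+O(e^{-n})$ on $Z_n$ such that, for every $m\in\Z$,
\[
X_{n+1}(w)\longmapsto X_n\circ P_n\big(\mu_n^m\,e^{\eta_n(w)}\big)
\]
is a holonomy map wherever it is defined.
\end{lemma}

\begin{proof}
The map $H=\Theta_n\circ P_n$ is univalent on $D(0,\rho_n/10)$. By \eqref{eq:Thetaprime}, $H'(0)=e^{-\theta_n}$ with $\theta_n=\lambda_{n-2}+O(n^4)$. Formula \eqref{eq:psi} becomes
\[
\psi_{n+1}(t)=H\big(\mu_n^{-m_n}\varphi_n(\ell_n(t)+iq_n)\big).
\]
On $\ell_n(U)+iq_n$ we have $|\varphi_n|\le Kn^4$ and $|\varphi_n'|\asymp1$. Differentiating at $t=0$ gives $|\mu_n|^{-m_n}\asymp|e^{\theta_n-\lambda_{n+1}}|$. Since $v_{n+1}=b_{n+1}\in\psi_{n+1}(U)$, it follows that
\[
v_{n+1}=H(\zeta_*),\qquad|\zeta_*|\le Kn^4\,|e^{\theta_n-\lambda_{n+1}}| .
\]
For $w\in Z_n$, both $|e^{\theta_n-w}|$ and $|\zeta_*|/|e^{\theta_n-w}|$ are therefore at most $\exp(-e^n+Kn^4)$. By Koebe's theorems, $v_{n+1}+e^{-w}$ lies in the image of $H$, and
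\[
H^{-1}(v_{n+1}+e^{-w})=e^{\theta_n-w}\big(1+O(e^{-n})\big).
\]
We call this quantity $e^{\eta_n(w)}$. The case $m=0$ follows from Lemma \ref{l:dulac}(2) and Proposition \ref{p:parameter}, and the general case from \eqref{eq:P}.
\end{proof}

\begin{definition}
An \emph{$n$-square} is a closed square of the grid $e^n(\Z+i\Z)$ such that the concentric disc of radius $e^{2n}$ is contained in $Z_n$. This disc is called its \emph{halo}. We view both in $T_{n+1}$.
\end{definition}

Such squares exist for all large $n$. Near an $n$-square, Cauchy's estimates give $\eta_n'=-1+O(e^{-n})$.

\begin{lemma}\label{l:meets}
The point $X_n(w_n)$ belongs to $\LL$, and every $n$-square meets $\LL$.
\end{lemma}

\begin{proof}
The set $\LL\cap U\subset T_{n+1}$ is infinite, since it contains $\gamma_{n+1,m}(0)$ for large $m$. Applying $\ell_n+iq_n$, we find $\zeta_0\neq0$ with $X_n\circ P_n(\zeta_0)\in\LL$. Iterating $G_n$ proves the first assertion. If $Q$ is an $n$-square, then $\eta_n(Q)$ contains a square of side $e^n-1$ parallel to the axes. This side exceeds both $2\pi$ and $\log|\mu_n|$. So $\mu_n^me^{\eta_n(w)}=\zeta_0$ for some $w\in Q$ and $m\in\Z$, and Lemma \ref{l:release} gives $X_{n+1}(w)\in\LL$.
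\end{proof}

\subsection{One step of the walk}

\begin{lemma}\label{l:step}
Every $n$-square $Q$ contains finitely many compact sets with disjoint interiors, called its \emph{children}, with the following properties.
\begin{enumerate}
\item Each child is the image of an $n'$-square, with $n'\in\{n+2,n-1\}$, under a univalent holonomy map from the halo of this square into $Q$. The child has diameter at most $1$. We call $n'$ its \emph{type}.
\item The children of each type cover a proportion at least $\frac12-Kn^{-3}$ of the area of $Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\sigma=e^{-n}\rho_n$. For $w\in Q$, let $\zeta(w)=\mu_n^me^{\eta_n(w)}$, where $m$ is the integer such that $\sigma/|\mu_n|<|\zeta(w)|\le\sigma$. Set $F(w)=P_n(\zeta(w))$. Say that $w$ is \emph{good} if it lies at distance at least $1$ from $\partial Q$ and
\begin{equation}\label{eq:good}
e^{4n}\le|\zeta(w)|\le\sigma/2,\qquad|\Re\zeta(w)|\ge K_1e^{-n}|\zeta(w)| .
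\end{equation}
By \eqref{eq:P}, we can choose the constant $K_1$ so that, at a good point, $\Re(F(w)-w_n)$ has the sign of $\Re\zeta(w)$ and absolute value between $e^{3n}$ and $\rho_n$.

Recall that $\Re w_n=\Re\lambda_n+O(n^4)$, and that $\rho_n$ is negligible compared with both $\Re(\lambda_{n+3}-\lambda_n)$ and $\Re(\lambda_n-\lambda_{n-3})$. The disc $D(F(w),e^{2n+5})$ is contained in $D_n\subset\Sigma$. It is therefore contained in $Z_{n+2}$ if the sign is positive, and in $Z_{n-1}$ if it is negative. Both zones are viewed in $T_n$, as $F(w)$ is. So $F(w)$ belongs to an $n'$-square $Q'$ whose halo lies in this disc, with $n'=n+2$ or $n'=n-1$ according to the sign.

On the same disc, $\varphi_n=\zeta(w)(1+O(e^{-2n}))$. Hence $\log\varphi_n$ is univalent there, and the local inverse of $F$ at $w$ extends to a univalent map from the disc into $D(w,Ke^{-2n})\subset Q$. It is a holonomy map by Lemma \ref{l:release}, and it remains an inverse branch of $F$. The image of $Q'$ under this branch is, by definition, a child. Different squares $Q'$ have disjoint interiors, and different inverse branches of $F$ on the same square have disjoint images. So the children have disjoint interiors. They are finite in number, because $m$ and $\Im\eta_n$ are bounded on $Q$. This proves (1).

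Every good point lies in a child of the corresponding type, so it remains to count the good points. We have
\[
\log\zeta(w)=\theta_n-w+m\log\mu_n+O(e^{-n}),\qquad\sigma/|\mu_n|\asymp e^{-n}.
\]
The first condition in \eqref{eq:good} thus holds, with $m$ independent of $\Im w$, as soon as $\Re w$ avoids a set which is periodic of period $\log|\mu_n|\asymp n^4$ and has length $O(n)$ in each period. Since $Q$ has side $e^n$, this excludes a proportion $O(n^{-3})$ of its vertical segments. On each remaining segment, $\arg\zeta(w)=\mathrm{const}-\Im w+O(e^{-n})$. So the second condition holds, with a prescribed sign of $\Re\zeta$, on a proportion $\frac12-O(e^{-n})$ of the segment. The points close to $\partial Q$ form a proportion $O(e^{-n})$ of $Q$. This proves (2).
\end{proof}

\subsection{Proof of Theorem \ref{t:main}}
Let $n_1$ be a large integer, and let $Q_0$ be a $2n_1$-square. We define generations of compact subsets of $Q_0$, called \emph{pieces}. Each piece has a type $n>n_1$, and is the image of an $n$-square $Q$ under a univalent holonomy map $g$ defined on the halo of $Q$. Generation $0$ consists of $Q_0$. The piece $g(Q)$ contributes to the next generation the images under $g$ of those children of $Q$ whose type exceeds $n_1$. By Lemma \ref{l:step}(1), these are again pieces. The pieces of a given generation have disjoint interiors.

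By \eqref{eq:koebe}, $|g'|^2$ is constant on $Q$ up to a factor $1+O(e^{-n})$. So the images of the children of each type cover a proportion at least $\frac12-K_2n^{-3}$ of $g(Q)$, where $K_2$ does not depend on the generation or on $n_1$. For the same reason, their diameters are at most half that of $g(Q)$.

Consider the weight $f(n)=\max(0,1-n_1/n)$. For $n>n_1$,
\[
\frac{f(n+2)+f(n-1)}2\ge f(n)+\frac{n_1(n-4)}{2n(n+2)(n-1)}\ge f(n)+\frac{n_1}{4n^2}.
\]
Since $f\le1$, for $n_1$ large we obtain
\[
\Big(\frac12-\frac{K_2}{n^3}\Big)\big(f(n+2)+f(n-1)\big)\ge f(n)\qquad\text{for all }n>n_1 .
\]
The discarded children have weight zero. Hence the sum, over the pieces of a generation, of the area multiplied by the weight of the type does not decrease with the generation. Its initial value is $\frac12\operatorname{area}(Q_0)$. The union $E_i$ of the pieces of generation $i$ thus has area at least $\frac12\operatorname{area}(Q_0)$. The $E_i$ are compact and nested, so their intersection $E$ satisfies the same bound.

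By Lemma \ref{l:meets}, every piece meets the saturated set $\LL$. The diameters of the pieces tend to $0$ and $\LL$ is closed, so $E\subset\LL$. Thus $\LL$ meets a transversal in a set of positive area, and it has positive Lebesgue measure in $\PP^2$. By Proposition \ref{p:limit}, it is the limit set and it is nowhere dense. The parameter $a$ tends to $0$ as $k\to\infty$.

Suppose finally that there is a foliation cycle. It does not charge the singular points, so it defines a nonzero holonomy invariant transverse measure $\nu$, finite on compact subsets of transversals \cite{Sullivan}. The support of $\nu$ is closed and saturated, hence contains $\LL$. By Lemma \ref{l:meets}, a small disc around $X_n(w_n)$ has positive mass. This disc is contracted to its center by the iterates of the holonomy map $G_n$, so the center is an atom of $\nu$. The leaf of this atom is dense in $\LL$, and therefore meets the compact disc $U\subset T_1$ in infinitely many points. They all have the same positive mass, a contradiction. \qed

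\begin{proof}[Proof of Corollary \ref{c:surfaces}]
Let $\pi:S\to\PP^2$ be a finite morphism, and pull back a foliation given by Theorem \ref{t:main}. The branch curve has no invariant component. Above a leaf $L$, the map $\pi$ is a finite branched covering. Hence every leaf $L'$ of the pull-back is mapped onto a leaf $L$, up to finitely many points, and $\pi(\overline{L'})=\overline L$. This set is not $\PP^2$, by Proposition \ref{p:wandering}, and it contains $\LL$. So $\overline{L'}\ne S$, and $\overline{L'}$ has positive measure because $\pi$ sends null sets to null sets.
\end{proof}

\end{document}
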